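# Coded caching with subpacketization $K^{\mathrm{poly}(\log^* K)}$, and denser Ruzsa–Szemerédi graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shangguan, Zhang and Ge showed that coded caching for $K$ users is possible with constant memory ratio, constant rate and subexponential subpacketization. The best bound implied by the existing literature is $K^{O(\log\log K)}$, which comes from a 2002 construction of Ruzsa–Szemerédi graphs by Fischer et al. We obtain $K^{(\log^*K)^{2+o(1)}}$, for every rational memory ratio and at any rate above the optimal Maddah-Ali–Niesen limit. To do this we improve the underlying extremal bound. We construct graphs on $2N$ vertices that decompose into $N^{1/(\log^*N)^{2+o(1)}}$ induced matchings of size $(1/2-\delta)N$. The previous record for matchings of any linear size was $N^{\Omega(1/\log\log N)}$.

## 1. Introduction

Logarithms are to base 2. We write $\log^{(i)}$ for the $i$-fold iterated logarithm, and $\log^*K$ for the least $i$ with $\log^{(i)}K\le1$.

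A $(K,F,Z,S)$ *placement delivery array* (PDA) [15] is an $F\times K$ array over $[S]\cup\{*\}$ with three properties:

1. Each column has $Z$ stars.
2. No integer is repeated in a row or column.
3. If two cells contain the same integer, the other two corners of their rectangle are stars.

A PDA gives a caching scheme for $K$ users with memory ratio $\mu=Z/F$, rate $S/F$ and subpacketization $F$. The problem posed in [11] is to minimize $F$ when the memory ratio and rate are constants.

### Previous results

The scheme of Maddah-Ali and Niesen [10] has rate $K(1-\mu)/(1+K\mu)$, which tends to $(1-\mu)/\mu$. No PDA has smaller rate [16], but the scheme needs $F=2^{\Theta(K)}$. Shangguan, Zhang and Ge [11] achieved constant rate with $F=2^{O(K^{1/t})}$ for each fixed $t$, and proved that $F=O(K)$ is impossible. Shanmugam, Tulino and Dimakis [12] achieved $F=K$, but with the unbounded rate $K^\delta$. A recent table of constructions appears in [14].

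A stronger bound at constant rate follows from work on Ruzsa–Szemerédi graphs. Fischer et al. [5] constructed $N$-vertex graphs that decompose into $N^{\Omega(1/\log\log N)}$ induced matchings of linear size. Goel, Kapralov and Khanna [7] obtained the same number of matchings, of size $(1/2-\delta)N$, in a bipartite graph with sides of size $N$. By Lemma 3 below, this gives PDAs with memory ratio $1/2+\delta$, rate at most 1, and
$$F=K^{O(\log\log K)}.$$
To my knowledge, the exponent $1/\log\log N$ has not been improved for any linear matching size. See [4, §6.2] and [6] for background, and [1, 9] for its status in 2026.

### New results

Put
$$\Gamma(K)=(\log^*K\cdot\log\log^*K)^2 .$$

**Theorem 1.** For every rational $\mu\in(0,1)$ and every $\varepsilon>0$ there is a constant $C$ such that, for all large $K$, there is a $(K,F,Z,S)$-PDA with
$$\frac ZF=\mu,\qquad \frac SF\le\frac{1-\mu}{\mu}+\varepsilon,\qquad F\le K^{C\,\Gamma(K)}.$$

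**Theorem 2.** For every $\delta\in(0,1/2)$ there is $c>0$ such that, for all large $N$, some bipartite graph with sides of size $N$ is the edge-disjoint union of at least $N^{c/\Gamma(N)}$ induced matchings, each of size $\lceil(1/2-\delta)N\rceil$.

Thus $\log\log$ is replaced by a function that grows more slowly than every fixed iterate of the logarithm. We do not obtain polynomial subpacketization, so that question from [11] remains open. The results are asymptotic, and the constants are large.

### Outline

The matchings are labelled by strings of $d\approx\log K$ bits. In [5], each label bit drives its own counter of range $\mathrm{poly}(d)$. This costs about $\log d$ bits of vertex description per label bit, which is the source of the $\log\log K$.

We let about $\log d$ label bits share one counter. Such a counter can be read at a given bit only if the earlier bits are known, so we need a separate test for each position at which two labels might first differ. We make all these tests hold at almost every vertex. To do so, we close the counter trajectories into cycles and compensate for each return jump by a move in an exponentially smaller structure of the same kind. This recursion has at most $\log^*K$ levels (Sections 3 and 4). Section 5 turns its output into induced matchings of linear size, and Section 6 enlarges the matchings.

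Translation by codewords and periodic slabs come from [5], and the use of sums of squares goes back to Behrend [2]. Sections 5 and 6 use a random DNF in the style of Talagrand [13] and the tribes function of Ben-Or and Linial [3].

## 2. Preliminaries

An *RS system of order $K$* is a family of matchings $E_1,\dots,E_K$ between disjoint finite sets $X,Y$ such that, for $u\ne v$, no edge of $E_v$ has both ends covered by $E_u$. Equivalently, the matchings are edge-disjoint and each is induced in their union. The next lemma is a form of the hypergraph correspondence in [11].

**Lemma 3.** An RS system of order $K$ whose matchings all have size $e$ gives a $(K,|X|,|X|-e,S)$-PDA with $S\le|Y|$.

*Proof.* Put $y$ in cell $(x,v)$ if $xy\in E_v$, and put stars elsewhere. Each column has $|X|-e$ stars. No symbol repeats in a column or row, since the $E_v$ are edge-disjoint matchings. Suppose that distinct cells $(x,v)$ and $(x',u)$ both contain $y$. If $(x,u)$ were not a star, $E_u$ would cover both ends of $xy\in E_v$. The same argument applies to $(x',v)$. ∎

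Finite sets carry the uniform probability measure. We write $\|\cdot\|$ for the $L^2$ norm and $\operatorname{sd}$ for standard deviation.

A *flow* on $\Omega$ is a function $f:\Omega^2\to[0,\infty)$ such that
$$f^{\rm out}(x):=\sum_yf(x,y)\le1,\qquad f^{\rm in}(y):=\sum_xf(x,y)\le1 .$$
Its *mass* is $\mathbb E f^{\rm out}=\mathbb Ef^{\rm in}$. Its *divergence* is $\operatorname{div}f=f^{\rm in}-f^{\rm out}$, which has mean zero. A *move* is a pair $(x,y)$ with $f(x,y)>0$.

We use Hoeffding's inequality [8] and three elementary facts.

* **Integrality.** A nonnegative matrix with all row and column sums at most 1 contains in its support a matching whose size is at least the sum of its entries.
* **Gilbert–Varshamov.** For $0<\epsilon<1/2$ there is a binary code of length $n$, distance at least $\epsilon n$ and size at least $2^{(1-H(\epsilon))n}$, where $H$ is the binary entropy.
* **Cutting cycles.** Let $\pi$ be a permutation of a finite set. Suppose that a set of *bad* points, of density at most $p$, meets every cycle. Then all but a $p\sigma$ fraction of the points can be covered by disjoint sequences $(x,\pi x,\dots,\pi^{\sigma-1}x)$ of distinct good points. To see this, remove the bad points and cut up each remaining arc, discarding fewer than $\sigma$ points per arc.

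A *$\sigma$-path* means a sequence of $\sigma$ distinct points.

## 3. Gadgets and the recursive step

Fix an integer $h\ge1$ and a number $\eta\in(0,1/10]$ with $1/\eta$ an integer. Given $m,b\ge1$, put $M=mb$ and $U=\{0,1\}^M$. A *label* $u\in U$ has bits $u_1,\dots,u_M$. They are grouped into $m$ consecutive *windows* $u[1],\dots,u[m]$ of $b$ bits each.

**Definition.** A *gadget* of shape $(m,b)$ with parameters $(\lambda,\psi,q)$ consists of:

* a finite set $\Omega=\Lambda\times T^h$, with points written $x=(x_0,x_1,\dots,x_h)$;
* functions $\Phi:T\times U\to\mathbb R$ and $\Psi_1,\dots,\Psi_m:\Omega\times U\to\mathbb R$, where we also set $\Psi_0=0$;
* a flow $f_v$ on $\Omega$ for every $v\in U$.

These must satisfy the following conditions.

**(G1)** For every move $(x,y)$ of $f_v$ and every $u\in U$, the difference
$$D(x,y;u)=\Phi(y_i,u)-\Phi(x_i,u)$$
is the same for all $i\in[h]$. It is nonnegative, and it is zero if $u=v$.

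**(G2)** If $(x,y)$ is a move of $f_v$ and $u,v$ agree in their first $l-1$ windows, then
$$D(x,y;u)+\Psi_l(y,u)-\Psi_l(x,u)\ \ge\ \mathbf 1\{u[l]\ne v[l]\}.$$

**(G3)** Every $f_v$ has mass at least $1-\eta$, and $\|\operatorname{div}f_v\|\le\lambda$.

**(G4)** $\displaystyle\sum_{l=1}^m\max_u\ \operatorname{sd}\big(\Psi_l(\cdot,u)-\Psi_{l-1}(\cdot,u)\big)\le\psi$.

**(G5)** For every $v$, $\displaystyle\frac1{|\Omega|}\sum_{(x,y)}f_v(x,y)\max_uD(x,y;u)\le q$, where the sum is over the moves of $f_v$.

The *overhead* of the gadget is $(\log|\Omega|)/M$.

The next lemma constructs the shared counters. Their cost per label bit is bounded whenever $\log R=O(b)$.

**Lemma 4.** Let $\sigma\ge2$ be an integer and put $R=9M\sigma/\eta$. There exist

* a set $P$ with $\log|P|=3m\log(9^bR)$,
* functions $z_1,\dots,z_M:P\times U\to[-25R,25R]$, and
* for each $v\in U$, disjoint $\sigma$-paths covering at least a $1-\eta$ fraction of $P$,

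with the following property. Suppose that bit $j$ lies in window $l$ and that $u,v$ agree in their first $j-1$ bits. Then $z_j(\cdot,u)$ increases by the same number $g=g_j(u,v)$ at every step of every path for $v$, and
$$\mathbf 1\{u_j\ne v_j\}\le g\le9\cdot\mathbf 1\{u[l]\ne v[l]\}.\tag{1}$$

*Proof.* Let $P=(\mathbb Z_{9^bR}^{\,3})^m$, with one triple for each window. Write $v_{l,i}$ for bit $i$ of window $l$, and put $V_l=\sum_{i=1}^bv_{l,i}3^{b-i}$. Let $\pi_v$ add $(1,V_l,V_l^2)$ to the $l$-th triple, for every $l$.

Suppose that $j$ is bit $k$ of window $l$. Put
$$B=3^{b-k},\qquad A=\sum_{i<k}u_{l,i}3^{b-i},\qquad\theta_j(u)=\sum_{i\ge k}u_{l,i}3^{k-i}\in[0,3/2).$$
For a point of $P$ whose $l$-th triple is $(p_0,p_1,p_2)$, define
$$c_{j,0}=p_0\bmod R,\qquad c_{j,1}=\frac{(p_1-Ap_0)\bmod RB}{B},\qquad c_{j,2}=\frac{(p_2-2Ap_1+A^2p_0)\bmod RB^2}{B^2}.$$
All three moduli divide $9^bR$, so these are well defined. Each $c_{j,e}$ is uniform on the multiples of $B^{-e}$ in $[0,R)$. It depends on $u$ only through the first $j-1$ bits. Set
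$$z_j=4\big(c_{j,2}-2\theta_j(u)c_{j,1}+\theta_j(u)^2c_{j,0}\big).$$
Then $|z_j|\le4(1+3+9/4)R=25R$.

Call a point bad for $v$ if one of the $3M$ numbers $c_{j,e}$, computed with label $v$, is at least $R-3$. Bad points have density at most $9M/R=\eta/\sigma$. They meet every cycle of $\pi_v$, because $c_{1,0}$ runs through all residues modulo $R$. Cutting cycles gives the required paths.

If $u,v$ agree before bit $j$, then $V_l-A=B\theta_j(v)$. At a good point, $\pi_v$ therefore increases $c_{j,0},c_{j,1},c_{j,2}$ by $1,\theta_j(v),\theta_j(v)^2$ respectively, with no wraparound. Hence
$$g=4\big(\theta_j(v)-\theta_j(u)\big)^2.$$
This lies in $[0,9]$, and it vanishes if $u[l]=v[l]$. If $u_j\ne v_j$, one of $\theta_j(u),\theta_j(v)$ is at least 1 and the other is below $1/2$, so $g\ge1$. ∎

**Lemma 5 (recursive step).** Suppose that there is a gadget on $\Omega$ of shape $(m,b)$ with parameters $(\lambda,\psi,q)$, where $\psi\ge M^2$. Let $n,\sigma\ge2$ be integers, and put
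$$b'=\lfloor(1-H(4\eta))n\rfloor,\qquad\lambda'=\frac{4\lambda\sqrt n}{\sigma},\qquad\psi'=\frac{500\,\sigma\psi}{\eta^2\sqrt n},\qquad q'=\frac{9q}\eta .$$
Assume $b'\ge1$ and $8e^{-\eta^2n}\le\lambda'\le\eta$. Then there is a gadget of shape $(M,b')$ with parameters $(\lambda',\psi',q')$ on $\Omega'=(P\times\Omega)^n$, where $P$ is given by Lemma 4.

*Proof.* We first construct a flow on one block $P\times\Omega$, and then combine $n$ blocks.

**Step 1: one block.** Fix $v\in U$. For $0\le s\le\sigma$ put
$$w_s(x)=\Big(1-\frac s\sigma\Big)f_v^{\rm in}(x)+\frac s\sigma f_v^{\rm out}(x).$$
For every path $(p_1,\dots,p_\sigma)$ for $v$, give $\tilde f_v$ the following moves:

* *forward moves* $(p_s,x)\to(p_{s+1},x)$ of weight $w_s(x)$, for $1\le s<\sigma$;
* *return moves* $(p_\sigma,x)\to(p_1,y)$ of weight $f_v(x,y)$.

For $1\le s\le\sigma$, the point $(p_s,x)$ has incoming weight $w_{s-1}(x)$ and outgoing weight $w_s(x)$. Thus $\tilde f_v$ is a flow, and
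$$\operatorname{mass}(\tilde f_v)\ge(1-\eta)^2\ge1-2\eta,\qquad\|\operatorname{div}\tilde f_v\|\le\lambda/\sigma.\tag2$$

Extend $D$ by setting it to zero on forward moves. Let $l(j)$ be the window containing bit $j$, and let $\Delta$ denote change along a move. If $u,v$ agree before bit $j$, then every move of $\tilde f_v$ satisfies
$$\Delta z_j+9\sigma\big(D+\Delta\Psi_{l(j)}\big)\ \ge\ g_j(u,v)\ \ge\ \mathbf 1\{u_j\ne v_j\},\tag3$$
where all functions are evaluated at label $u$. On a forward move the left side equals $g$. On a return move $\Delta z_j=g-\sigma g$, and the remaining term is at least $\sigma g$ by (G2) and (1).

**Step 2: new labels and functions.** Choose an injective code $\mathcal C:\{0,1\}^{b'}\to\{0,1\}^n$ of distance at least $4\eta n$. A new label $\mathbf u$ has $M$ windows of $b'$ bits. For $a\in[n]$, define the old label $u^a\in U$ by
$$u^a_j=\mathcal C(\mathbf u[j])_a\qquad(j\in[M]).$$
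If $\mathbf u,\mathbf v$ agree before window $j$, then $u^a,v^a$ agree before bit $j$ for every $a$.

Write $\Omega'=\Lambda'\times(T')^h$, where $\Lambda'=(P\times\Lambda)^n$ and $T'=T^n$. For $(t^a)_a\in T'$ and $(p^a,x^a)_a\in\Omega'$, define
$$\Phi'=\frac{9\sigma}{\eta n}\sum_{a=1}^n\Phi(t^a,u^a),\qquad\Psi'_j=\frac1{\eta n}\sum_{a=1}^n\Big(z_j(p^a,u^a)+9\sigma\Psi_{l(j)}(x^a,u^a)\Big).$$

**Step 3: new flows, and (G3).** Fix a new label $\mathbf v$. Complete each $\tilde f_{v^a}$ to a stochastic matrix by letting a point *stay* where it is with probability $1-\tilde f^{\rm out}_{v^a}$. The column sums of this matrix are $1+\operatorname{div}\tilde f_{v^a}$.

Let $\kappa$ be the tensor product of these $n$ matrices. Its row sums are 1. Write its column sums as $1+G$. Divergences have mean zero, so (2) gives
$$\|G\|^2=\prod_a\big(1+\|\operatorname{div}\tilde f_{v^a}\|^2\big)-1\le e^{(\lambda'/4)^2}-1\le(3\lambda'/8)^2 .$$

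Let $G_+$ and $G_-$ be the positive and negative parts of $G$. For $\xi,\zeta\in\Omega'$ put
$$\hat f(\xi,\zeta)=\frac{\kappa(\xi,\zeta)}{1+G_+(\zeta)}.$$
This is a flow, with $\hat f^{\rm in}=1-G_-$ and $\hat f^{\rm out}=1-\rho$, where
$$\rho(\xi)=\sum_\zeta\kappa(\xi,\zeta)\frac{G_+(\zeta)}{1+G_+(\zeta)} .$$
By Jensen's inequality,
$$\|\rho\|^2\le\mathbb E\,\frac{(1+G)G_+^2}{(1+G_+)^2}\le\|G\|^2.$$
So $\hat f$ has mass at least $1-3\lambda'/8$, and $\|\operatorname{div}\hat f\|\le3\lambda'/4$.

Obtain $f'_{\mathbf v}$ from $\hat f$ by deleting every move in which more than $3\eta n$ blocks stay. Under $\kappa$ with a uniform starting point, the blocks stay independently, each with probability at most $2\eta$. By Hoeffding's inequality the deleted flow has mass at most $e^{-2\eta^2n}$. Its incoming and outgoing weights lie in $[0,1]$, so each has norm at most $e^{-\eta^2n}\le\lambda'/8$. Hence $\|\operatorname{div}f'_{\mathbf v}\|\le\lambda'$, and the mass of $f'_{\mathbf v}$ is at least $1-\lambda'\ge1-\eta$. This proves (G3).

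**Step 4: the other conditions.** Along a move of $f'_{\mathbf v}$, each of the $h$ copies of $\Phi'$ increases by
$$D'=\frac{9\sigma}{\eta n}\sum_aD_a.$$
Here $D_a$ is the value of $D$ in block $a$ at label $u^a$, and it is zero unless that block makes a return move. This proves (G1).

There are at most $|P|/\sigma$ paths for each old label. Under $\kappa$ with a uniform start, (G5) therefore gives $\mathbb E\max_{u^a}D_a\le q/\sigma$. Since $f'_{\mathbf v}\le\kappa$, condition (G5) holds with $q'=9q/\eta$.

For (G2), suppose that $\mathbf u,\mathbf v$ agree before window $j$. Summing (3) gives
$$D'+\Delta\Psi'_j\ \ge\ \frac1{\eta n}\,\#\{a:\text{block }a\text{ does not stay, and }u^a_j\ne v^a_j\}\ \ge\ 0 .$$
If $\mathbf u[j]\ne\mathbf v[j]$, the count is at least $4\eta n-3\eta n=\eta n$, as required.

For (G4), put $z_0=0$ and $l(0)=0$. Each $\Psi'_j-\Psi'_{j-1}$ is a sum of $n$ independent terms. We have $|z_j-z_{j-1}|\le50R$, and $\Psi_{l(j)}-\Psi_{l(j-1)}$ vanishes unless bit $j$ begins a window. The sum in (G4) is therefore at most
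$$\frac{50RM+9\sigma\psi}{\eta\sqrt n}=\frac{\sigma}{\eta\sqrt n}\Big(\frac{450M^2}\eta+9\psi\Big)\le\psi'.\qquad∎$$

Note that $\lambda'\psi'=(2000/\eta^2)\lambda\psi$, whatever the values of $n$ and $\sigma$.

## 4. Iterating the construction

From now on $K$ is sufficiently large, and
$$J=\log^*K,\qquad\eta=J^{-2},\qquad Q=J^{10J},\qquad h=\lceil14\log Q\rceil=O(J\log J).$$

**Proposition 6.** There is a gadget with $M\ge\log K$, $\ \psi\le1/100$, $\ 4q<2^{h-1}$ and $\log|\Omega|=O(h\log K)$.

*Proof.* **Sizes.** Let $r$ be least with $\lceil\log^{(r+1)}K\rceil\le Q^{10}$. For large $K$ we have $2\le r<J$. Put $a_i=\lceil\log^{(r+1-i)}K\rceil$ for $0\le i\le r$. Then
$$a_{i-1}=\lceil\log a_i\rceil,\qquad10\log Q\le a_0\le Q^{10}<a_1.$$
Since $a_{i-1}^2\le a_i$, induction gives $a_0\cdots a_i\le a_i^2$.

Define
$$n_i=a_i\ \ (i<r),\qquad n_r=\lceil2a_r/M_{r-1}\rceil,$$
where $b_0=n_0$, $\ b_i=\lfloor(1-H(4\eta))n_i\rfloor$ for $i\ge1$, and $M_i=b_0\cdots b_i$. Since $2\le M_{r-1}\le a_{r-1}^2$, we have $\sqrt{a_r}\le n_r\le a_r$. Consequently, for $1\le i\le r$,
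$$n_i>Q^{10},\qquad\log n_i\le n_{i-1}\le3\log n_i,\qquad b_i\ge(1-1/J)n_i.\tag4$$
The last inequality uses $H(4\eta)=O(J^{-2}\log J)$. It also follows that $a_r\le M_r\le3a_r$, where $a_r=\lceil\log K\rceil$.

**The initial gadget.** We construct a gadget of shape $(1,n_0)$ with overhead $O(h)$ and parameters
$$\lambda_0=\frac1{Qn_0^2},\qquad\psi_0=n_0^2,\qquad q_0=Q^{12}.$$
Split a label $v$ into $d=\lceil n_0/\lfloor\log Q\rfloor\rceil$ groups of at most $\lfloor\log Q\rfloor$ bits. Read the groups as integers $\bar v_1,\dots,\bar v_d\in[0,Q)$. Put
$$\sigma_0=\frac4{\eta\lambda_0},\qquad L=\frac{6dhQ^2\sigma_0}\eta.$$
Let $\Lambda$ be a single point and let $T=(\mathbb Z_L^3)^d$, with residues represented in $[0,L)$. Set $\Psi_1=0$ and
$$\Phi(t,u)=\sum_{k=1}^d\big(t_{k,2}-2\bar u_kt_{k,1}+\bar u_k^2t_{k,0}\big).$$

Let $\pi_v$ add $(1,\bar v_k,\bar v_k^2)$ to the $k$-th triple, for every $k$, in each of the $h$ copies of $T$. Call a point bad if one of its coordinates is at least $L-Q^2$. Bad points meet every cycle and have density at most $\eta/(2\sigma_0)$. Cutting cycles gives $\sigma_0$-paths covering at least a $1-\eta/2$ fraction of $\Omega$.

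Define $f_v$ by giving the $s$-th step of each path the weight
$$\min\{1,\ \lambda_0s,\ \lambda_0(\sigma_0-s)\}.$$
Then $|\operatorname{div}f_v|\le\lambda_0$ everywhere. At most $2/\lambda_0=\eta\sigma_0/2$ points of each path have outgoing weight below 1, so the mass is at least $1-\eta$.

On every move, $D=\sum_k(\bar v_k-\bar u_k)^2$. This is zero if $u=v$, and otherwise lies in $[1,Q^{12}]$. Thus (G1)–(G5) hold. Finally, $\log L=O(\log Q)$ and $d=O(n_0/\log Q)$, so the overhead is $\omega_0=3dh(\log L)/n_0=O(h)$.

**The recursion.** For $i=1,\dots,r$, apply Lemma 5 with $n=n_i$ and $\sigma=\sigma_i$, where
$$\sigma_i=n_i^3\quad(i<r),\qquad\sigma_r=\big\lceil4\lambda_{r-1}\sqrt{n_r}/\eta\big\rceil .$$
Gadget $i$ has shape $(M_{i-1},b_i)$. Denote its parameters by $(\lambda_i,\psi_i,q_i)$.

We check the hypotheses of the lemma. For $1\le i<r$, induction gives $\psi_i\ge n_i^2\psi_{i-1}\ge M_i^2$, and we have $\lambda_i=4\lambda_{i-1}n_i^{-5/2}$. Hence, by (4), for every $1\le i\le r$,
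$$1/\lambda_{i-1}\le Q(n_0\cdots n_{i-1})^3\le Qn_{i-1}^6\le\sqrt{n_i}.$$
For $1\le i<r$ this gives $n_i^{-3}\le\lambda_i\le\lambda_0\le\eta$. For $i=r$ it gives $2\le\sigma_r\le n_r^3$ and $\eta/2\le\lambda_r\le\eta$. Since $\eta^2n_i\ge\sqrt{n_i}$, in all cases $8e^{-\eta^2n_i}\le n_i^{-3}\le\lambda_i\le\eta$.

**The final parameters.** We have $\lambda_r\psi_r=(2000J^4)^r/Q$. Therefore
$$\psi_r\le\frac{2J^2(2000J^4)^J}{J^{10J}}\le\frac1{100},\qquad q_r=Q^{12}(9J^2)^r\le Q^{13}.$$
In particular $4q_r<2^{h-1}$.

At step $i$ we have $R=9M_{i-1}\sigma_i/\eta\le n_i^5$ and $b_{i-1}\ge\frac12\log n_i$. Thus
$$\frac{\log|P|}{M_{i-1}}=3\log9+\frac{3\log R}{b_{i-1}}\le40 .$$
The overheads therefore satisfy
$$\omega_i\le\frac{n_i}{b_i}(\omega_{i-1}+40)\le\frac{\omega_{i-1}+40}{1-1/J}.$$
Since $r<J$, we get $\omega_r\le4(\omega_0+40J)=O(h)$. So $\log|\Omega|=\omega_rM_r=O(h\log K)$. ∎

## 5. From a gadget to induced matchings

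**Proposition 7.** For all large $K$ there is an RS system of order $K$ on two sides of equal size $N\le K^{O(\Gamma(K))}$, in which every matching has at least $N/192$ edges.

*Proof.* Take the gadget of Proposition 6. It has at least $K$ labels.

**Step 1: an equality test.** Call $x\in\Omega$ *$u$-typical* if
$$|\Psi_l(x,u)-\mathbb E\Psi_l(\cdot,u)|\le1/4\quad\text{for all }l.$$
By telescoping and (G4), the maximum of these deviations has expectation at most $\psi$. So at most a $4\psi$ fraction of the points are not $u$-typical.

From $f_v$, delete all moves with an end that is not $v$-typical, and all moves with $\max_uD>4q$. By (G3) and (G5), the remaining mass is at least $1-\eta-8\psi-1/4\ge1/2$. By integrality, the remaining moves contain a matching $\mathcal M_v$ between two copies of $\Omega$ with $|\mathcal M_v|\ge|\Omega|/2$.

For $i\in[h]$ and $t\in T$, define
$$\chi_i(t,u)=\lfloor2^{2-i}\Phi(t,u)\rfloor\bmod3 .$$
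We claim that, if $(x,y)\in\mathcal M_v$ and both $x$ and $y$ are $u$-typical, then
$$u=v\quad\Longleftrightarrow\quad\chi_i(x_i,u)=\chi_i(y_i,u)\ \text{ for all }i\in[h].\tag5$$
If $u=v$, this follows from (G1). If $u\ne v$, apply (G2) at the first window where they differ. Typicality gives $D(x,y;u)\ge1/2$, and we also have $D\le4q<2^{h-1}$. So $2^{2-i}D\in[1,2)$ for some $i\in[h]$. For this $i$ the two floors differ by 1 or 2, which proves (5).

Simply prescribing all $h$ values $\chi_i$ would give matchings of density about $3^{-h}$. We avoid this loss by hiding the coordinates $x_i$ and $y_i$ in larger tables.

**Step 2: patterns.** There is a family $\mathcal P\subseteq[2h]^h$ with $3^h/24\le|\mathcal P|\le3^h$ such that
$$\sum_{\tau'\in\mathcal P\setminus\{\tau\}}3^{-\operatorname{dist}(\tau,\tau')}\le\frac12\qquad\text{for all }\tau\in\mathcal P,\tag6$$
where $\operatorname{dist}$ is Hamming distance.

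To see this, sample $\lceil3^h/12\rceil$ independent uniform words. For any two of them,
$$\mathbb E\,3^{-\operatorname{dist}}=3^{-h}(1+1/h)^h\le e\,3^{-h}.$$
For each sampled word, the sum over the other sampled words has expectation at most $e/12<1/4$. By Markov's inequality, in some outcome at least half the words have sum at most $1/2$. Keep those words. They are distinct, since a repeated word has sum at least 1.

**Step 3: tables.** A *table* is an $h\times2h$ array with entries in $T\times\mathbb Z_3$. An entry $(t,\phi)$ in row $i$ is *$u$-active* if $\chi_i(t,u)=\phi$. Exactly one third of the possible entries of each cell are $u$-active.

A pattern $\tau\in\mathcal P$ selects the cells $(i,\tau_i)$. It is *$u$-active* in a table if all its entries are.

A *punctured table* is a pair $(\tau,\xi^\circ)$, where $\tau\in\mathcal P$ and $\xi^\circ$ fills all cells outside $\tau$. It is *$u$-safe* if every other pattern in $\mathcal P$ has a filled cell that is not $u$-active. In any completion of a $u$-safe punctured table, only $\tau$ can be $u$-active.

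Let $\mathcal T$ be the set of tables and $\mathcal D$ the set of punctured tables. Then
$$|\mathcal D|=\frac{|\mathcal P|\,|\mathcal T|}{(3|T|)^h}.$$
By (6) and a union bound, for every $u$ at least half of $\mathcal D$ is $u$-safe.

**Step 4: the matchings.** Each side of the graph is a copy of $\Lambda\times\mathcal T\times\mathcal D$. Its size is
$$N\le(3^h|\Omega|)^{4h+1}=K^{O(h^2)}=K^{O(\Gamma(K))}.$$

The matching $E_v$ has one edge for each choice of $(x,y)\in\mathcal M_v$ and of two $v$-safe punctured tables $(\tau,\xi^\circ)$ and $(\tau',\zeta^\circ)$. To define this edge, put $\phi_i=\chi_i(x_i,v)=\chi_i(y_i,v)$. Complete $\xi^\circ$ to $\xi$ by inserting $(x_i,\phi_i)$ in row $i$ for each $i$. Complete $\zeta^\circ$ to $\zeta$ by inserting $(y_i,\phi_i)$ in the same way. The edge joins
$$\big(x_0,\ \xi,\ (\tau',\zeta^\circ)\big)\quad\text{to}\quad\big(y_0,\ \zeta,\ (\tau,\xi^\circ)\big).\tag7$$

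Given $v$, the left end determines $\tau$ as the unique $v$-active pattern of $\xi$. It therefore determines $x$, then $y$, and hence all the choices. The same holds for the right end. So $E_v$ is a matching, and
$$\frac{|E_v|}N\ge\frac{(|\Omega|/2)(|\mathcal D|/2)^2}{|\Lambda|\,|\mathcal T|\,|\mathcal D|}=\frac{|\mathcal P|}{8\cdot3^h}\ge\frac1{192}.$$

Now suppose that $E_u$ covers both ends of the edge (7). Since it covers the left end, $\xi$ has a unique $u$-active pattern. Moreover, $x_0$ together with the $T$-entries on that pattern forms a $u$-typical point.

Since $E_u$ covers the right end, $(\tau,\xi^\circ)$ is $u$-safe. The active pattern must therefore be $\tau$. Thus $x$ is $u$-typical and $\chi_i(x_i,u)=\phi_i$ for all $i$.

Symmetrically, $y$ is $u$-typical and $\chi_i(y_i,u)=\phi_i$ for all $i$. By (5), $u=v$. The $E_v$ therefore form an RS system, and we keep $K$ of them. ∎

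## 6. Reaching the optimal rate

The last lemma enlarges the matchings of any RS system at polynomial cost.

**Lemma 8.** For all $c,\alpha,\delta\in(0,1)$ there is an integer $s$ with the following property. Suppose that an RS system has two sides of size $N$ and matchings of size at least $cN$. Put $W=(2N)^s$. Then, for all positive integers $a,b$, there is an RS system of the same order, with sides of sizes $aW$ and $bW$, whose matchings have size at least
$$(1-\delta)\min\{a\alpha,\ b(1-\alpha)\}\,W .$$

*Proof.* Let the given system be $(E_v)$ on $V=X\cup Y$. Call a vertex *$u$-on* if it lies in $X$ and is not covered by $E_u$, or lies in $Y$ and is covered by $E_u$. Otherwise call it *$u$-off*. Exactly half of $V$ is $u$-on.

A *$v$-step* replaces the $X$-end of an edge of $E_v$ by its $Y$-end. It turns a $v$-off vertex into a $v$-on vertex. For $u\ne v$, it never turns a $u$-off vertex into a $u$-on vertex.

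Let $w$ be large, and put
$$p=2^{-w},\qquad k=\lceil2^w\ln(1/\alpha)\rceil,\qquad s=wk.$$
Below, $o(1)$ refers to $w\to\infty$ and depends only on $c$ and $\alpha$.

A tuple in $V^w$ is *$u$-full* if all its entries are $u$-on. Let $A_u\subseteq(V^w)^k$ consist of the sequences with no $u$-full tuple, and let $B_u$ be its complement. The density of $A_u$ is $\alpha_w=(1-p)^k=\alpha+o(1)$. We have
$$\text{for }u\ne v,\text{ applying }v\text{-steps to entries never leads from }A_u\text{ to }B_u.\tag8$$

Fix $v$. For a $v$-full tuple $t$, let $\beta(t)$ be the number of its entries in $Y$. Call $t$ *rich* if $\beta(t)\ge cw/2$. For a uniformly random full tuple, $\beta$ is binomial with success probability $|E_v|/N\ge c$. By Chebyshev's inequality, at most a $4/(cw)$ fraction of the full tuples are not rich.

A rich tuple $t$ has $\beta(t)$ *predecessors*, obtained by undoing a $v$-step in one entry. A predecessor has exactly one $v$-off entry, so it determines $t$.

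Choose a uniformly random tuple that is not $v$-full. If it is a predecessor of a rich tuple $t$, replace it by $t$ with probability $1/\beta(t)$. The result has density $(1-\gamma)/(1-p)$ with respect to the uniform measure, where

* $\gamma=1/\beta(t)$ on the predecessors of each rich tuple $t$;
* $\gamma=1$ on full tuples that are not rich;
* $\gamma=0$ elsewhere.

We have $\mathbb E\gamma=p$ and $\mathbb E\gamma^2\le6p/(cw)$. So this density has second moment at most $1+24p/(cw)$.

Perform this operation independently on $k$ tuples. We obtain a pair $(\xi,\zeta)$ in which $\xi$ is uniform on $A_v$ and $\zeta$ is reached from $\xi$ by $v$-steps. The density of $\zeta$ has second moment at most $\exp(24pk/(cw))=1+o(1)$. Hence $\zeta$ is within $o(1)$ of uniform in total variation.

We have $\zeta\in A_v$ exactly when $\zeta=\xi$. On this event, the unnormalized law of $\xi$ is therefore within $o(1)$ of $\alpha_w$ times the uniform law on $A_v$. It follows that, conditioned on $\zeta\in B_v$, the two marginals are within $o(1)$ of uniform on $A_v$ and on $B_v$.

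View this conditional law as a matrix. Scale down each row whose sum exceeds $1/|A_v|$ until its sum equals that value. Then do the same for columns whose sums exceed $1/|B_v|$. The total weight remaining is $1-o(1)$.

Take $V^s\times[a]$ and $V^s\times[b]$ as the new sides. Spread the weight of each pair $(\xi,\zeta)$ evenly over its $ab$ copies, and multiply all weights by $\min\{a|A_v|,b|B_v|\}$. All row and column sums are now at most 1. For large $w$, integrality gives a matching $E'_v$ of the required size.

The matching $E'_u$ covers only copies of $A_u$ on the left and copies of $B_u$ on the right. Every edge of $E'_v$ arises from $v$-steps. By (8), these matchings form an RS system. ∎

**Proof of Theorem 1.** Choose $\alpha\in(1-\mu,1)$ and positive integers $a,b$ such that $\mu a$ is an integer and
$$\frac\alpha{1-\alpha}\le\frac ba\le\frac{1-\mu}\mu+\varepsilon .$$
Choose $\delta>0$ with $(1-\delta)\alpha\ge1-\mu$. Apply Lemma 8 with $c=1/192$ to the system of Proposition 7. The left side has size
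$$F=a(2N)^s\le K^{C\,\Gamma(K)},$$
and every matching has at least $(1-\mu)F$ edges. Delete edges until each matching has exactly this many. Lemma 3 then gives a PDA with $Z=\mu F$ and $S/F\le b/a$. ∎

**Proof of Theorem 2.** Apply Lemma 8 with $a=b=1$ and $\alpha=1/2$ to the system of Proposition 7. For all large $K$, this gives an RS system of order $K$ with sides of size $N_0\le K^{C\Gamma(K)}$ and matchings of size at least $(1-\delta)N_0/2$. Here $C$ depends only on $\delta$.

Given a large $N$, take $K=\lceil N^{c/\Gamma(N)}\rceil$, with $c$ small enough that $N_0\le\sqrt N$. Take $\lfloor N/N_0\rfloor$ disjoint copies of the system, unite the matchings with the same label, and pad each side with isolated vertices to size $N$. Each matching has at least
$$\tfrac12(1-\delta)(N-\sqrt N)\ge(1/2-\delta)N$$
edges. Deleting surplus edges completes the proof. ∎

## References

1. S. Assadi, M. Jiang, M. Xiang. Semi-streaming matching in a single pass I: A new framework for lower bounds via blueprints. arXiv:2607.14644, 2026.
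2. F. A. Behrend. On sets of integers which contain no three terms in arithmetical progression. *Proc. Nat. Acad. Sci. USA* 32, 1946.
3. M. Ben-Or, N. Linial. Collective coin flipping, robust voting schemes and minima of Banzhaf values. *FOCS*, 1985.
4. D. Conlon, J. Fox. Graph removal lemmas. arXiv:1211.3487.
5. E. Fischer, E. Lehman, I. Newman, S. Raskhodnikova, R. Rubinfeld, A. Samorodnitsky. Monotonicity testing over general poset domains. *STOC*, 2002.
6. J. Fox, H. Huang, B. Sudakov. On graphs decomposable into induced matchings of linear sizes. arXiv:1512.07852.
7. A. Goel, M. Kapralov, S. Khanna. On the communication and streaming complexity of maximum bipartite matching. *SODA*, 2012.
8. W. Hoeffding. Probability inequalities for sums of bounded random variables. *J. Amer. Statist. Assoc.* 58, 1963.
9. Y. P. Liu, K. Naidu, H.-A. Nguyen, J. Sundaresan. An unconditional space-approximation lower bound for semi-streaming matching. arXiv:2610.36577, 2026.
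10. M. A. Maddah-Ali, U. Niesen. Fundamental limits of caching. *IEEE Trans. Inf. Theory* 60, 2014.
11. C. Shangguan, Y. Zhang, G. Ge. Centralized coded caching schemes: A hypergraph theoretical approach. arXiv:1608.03989; *IEEE Trans. Inf. Theory* 64, 2018.
12. K. Shanmugam, A. M. Tulino, A. G. Dimakis. Coded caching with linear subpacketization is possible using Ruzsa–Szemerédi graphs. arXiv:1701.07115.
13. M. Talagrand. How much are increasing sets positively correlated? *Combinatorica* 16, 1996.
14. J. Wang, G. Pang, M. Cheng, J. Wu, X. Cao. Coded caching with linear subpacketization via Hamming distance and linear codes. arXiv:2611.37824, 2026.
15. Q. Yan, M. Cheng, X. Tang, Q. Chen. On the placement delivery array design for centralized coded caching scheme. *IEEE Trans. Inf. Theory* 63, 2017.
16. Q. Yu, M. A. Maddah-Ali, A. S. Avestimehr. The exact rate-memory tradeoff for caching with uncoded prefetching. *IEEE Trans. Inf. Theory* 64, 2018.
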